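\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cover}[1]{\stackrel{#1}{\Longrightarrow}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\begin{document}
\begin{center}
{\Large \bf Connecting orbits and chaos for the Kuramoto-Sivashinsky PDE on the line: all small values of the viscosity}

\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\vskip 0.5cm

\begin{abstract}
We prove that the Kuramoto-Sivashinsky PDE with odd and periodic boundary conditions is chaotic for every sufficiently small viscosity $\nu$, that is, on every sufficiently long interval. It has two periodic orbits with infinitely many homoclinic and heteroclinic connections, and its topological entropy is at least $c/\nu$. Apart from a discrete set of $\nu$, both orbits are hyperbolic, the number of their unstable directions is of order $\nu^{-1/2}$, and they have topologically transverse homoclinic orbits. The proof starts from the estimates validated by Wilczak and Zgliczy\'nski for $\nu=0.1212$ and needs no further computation.
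\end{abstract}

\section{Introduction}

This paper has two aims. The first is to pass from one value of the parameter in the Kuramoto-Sivashinsky equation, for which chaos and connecting orbits are known, to all small values. The second is to show that the resulting chaos is robust in the whole phase space, although the number of unstable directions grows without bound.

We study the KS equation
\begin{equation}\label{eq:KS}
u_t=-\nu u_{xxxx}-u_{xx}+(u^2)_x,\qquad \nu>0,
\end{equation}
under the conditions
\begin{equation}\label{eq:bc}
u(t,-x)=-u(t,x),\qquad u(t,x+2\pi)=u(t,x).
\end{equation}
Our phase space $H$ consists of the odd $2\pi$-periodic functions of class $H^1$. A change of units gives the equation with $\nu=1$ and period $2\pi\nu^{-1/2}$, so small $\nu$ means a long interval. A \emph{connecting orbit} from one periodic orbit to another (or to the same one) is a non-periodic full trajectory that approaches the first as $t\to-\infty$ and the second as $t\to+\infty$.

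Wilczak and Zgliczy\'nski proved the following theorem with computer assistance.

\begin{theorem}{\rm\cite[Thm.~1]{WZ1}, \cite[Thm.~2]{WZ2}}\label{thm:WZ}
For $\nu=\nu_0:=0.1212$ the system (\ref{eq:KS})--(\ref{eq:bc}) has a compact invariant set containing two periodic orbits $u^1,u^2$, trajectories that visit neighbourhoods of these orbits in any order, and infinitely many connecting orbits from $u^i$ to $u^j$ for all $i,j\in\{1,2\}$.
\end{theorem}

Our first result extends these conclusions to a whole range of the parameter.

\begin{theorem}\label{thm:all}
There are $\nu_*,c>0$, an integer $m_0$ and a compact interval $\mathcal I$ with $\nu_0$ in its interior, such that for every
$$\nu\in(0,\nu_*]\cup\mathcal I$$
the system (\ref{eq:KS})--(\ref{eq:bc}) has a compact invariant set $\mathcal A_\nu$, containing two distinct periodic orbits $u^1_\nu,u^2_\nu$, with the following properties.
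\begin{enumerate}
\item For all $i,j\in\{1,2\}$ it contains infinitely many geometrically different connecting orbits from $u^i_\nu$ to $u^j_\nu$.
\item It contains trajectories that follow $u^1_\nu$ and $u^2_\nu$ alternately, with any prescribed numbers $m_i\geq m_0$, $i\in\Z$, of returns to a section. It contains periodic orbits with arbitrarily large minimal periods.
\item The topological entropy of the semiflow on $\mathcal A_\nu$ is at least $c/\nu$.
\end{enumerate}
Compactness and convergence hold in every Sobolev space $H^s$.
\end{theorem}

For small $\nu$ the set $\mathcal A_\nu$ is obtained by rescaling. It lies in the invariant subspace of $2\pi/k$-periodic functions, with $k$ of order $\nu^{-1/2}$. Rescaling gives no information about the remaining directions, and so it does not tell whether the chaos survives a perturbation that destroys this subspace. Most of the paper is devoted to this question.

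\begin{theorem}\label{thm:robust}
The objects in Theorem~\ref{thm:all} can be chosen so that there is a set $\mathcal N\subset(0,\nu_*]$, with no accumulation point other than $0$, such that for $\nu\in(0,\nu_*]\setminus\mathcal N$ and $j=1,2$ the following holds.
\begin{enumerate}
\item The orbit $u^j_\nu$ is hyperbolic in $H$. The number of its unstable multipliers lies between $c\nu^{-1/2}$ and $C\nu^{-1/2}$, where $c,C>0$ do not depend on $\nu$.
\item It has infinitely many homoclinic orbits that are topologically transverse in $H$. Each is an isolated intersection of the stable and unstable manifolds with index $\pm1$.
\item Let $G\colon H\to H$ be smooth and bounded on bounded sets, and add $\varepsilon G(u)$ to the right-hand side of (\ref{eq:KS}). For all small $|\varepsilon|$ the continuation of $u^j_\nu$ has infinitely many homoclinic orbits and lies in a compact invariant set of positive entropy.
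\end{enumerate}
\end{theorem}

Periodic orbits of the KS equation have been validated for many individual parameters, see for example \cite{Z,AK,LM}. Cadiot \cite{Ca} has recently validated a transverse homoclinic orbit for a Navier--Stokes flow, which gives chaos near one value of the viscosity. Chaos in the KS equation on long intervals is well documented numerically \cite{EBMR}, but we know of no earlier proof that covers all small $\nu$.

Several of our tools are classical. The rescaling of solutions is standard in bifurcation studies of the KS equation \cite{KNS}. That a topological crossing produces chaos is due, for diffeomorphisms, to Burns and Weiss \cite{BW}. The spectral gaps we use are those behind inertial manifolds \cite{FNST}. Sending a quasimomentum to complex infinity is an idea of Thomas \cite{T,Ku}. Orbits with several excursions were used to get rid of tangencies, in other settings, in \cite{CR,R}.

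There are two new ingredients. Theorem~\ref{thm:indep} says that the Floquet multipliers of Bloch waves along \emph{any} periodic orbit satisfy no multiplicative relation identically in the quasimomentum. Theorem~\ref{thm:excursions} turns the absence of such relations into homoclinic orbits that are transverse in all directions normal to the invariant subspace.

Let us also say what is not proved. We have no numerical value for $\nu_*$, and we do not know whether $\mathcal N$ can be taken empty. Inside the invariant subspace we cannot exclude a tangency of finite odd order. Finally, the numerical evidence suggests entropy of order $\nu^{-3/2}$, and our bound is weaker than that.

The paper is organized as follows. Section~\ref{sec:tools} contains the geometric tools. In Section~\ref{sec:KS} we prove Theorem~\ref{thm:all} and reduce Theorem~\ref{thm:robust} to a statement about the variational equation. That statement is proved in Section~\ref{sec:var} for the periodic orbits and in Section~\ref{sec:hom} for the homoclinic ones. The appendix contains a lemma on asymptotic expansions.

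\section{Geometric tools from dynamics - saddles and crossings}\label{sec:tools}

\subsection{Poincar\'e maps and saddles}

The KS equation defines a local semiflow $\varphi(t,u)$ on $H$. For $t>0$ it is analytic in $(\nu,t,u)$ and maps small neighbourhoods into compact sets \cite[Sec.~3.3--3.5]{He}. A bounded set made of full trajectories is bounded, and hence relatively compact, in every $H^s$. The same is true for other spatial periods.

By a \emph{Poincar\'e map} we mean a map $z\mapsto\varphi(\tau(z),z)$ between two affine hyperplanes (sections), where $\tau>0$ is continuous and the flow is transverse to the sections. By the implicit function theorem, it extends to an analytic compact map near each point of its domain.

A \emph{saddle} is a hyperbolic fixed point $p$ of a Poincar\'e map $f$ with $d\geq1$ unstable multipliers. Its local invariant manifolds are analytic graphs over the spectral subspaces of $Df(p)$. Subtracting the graph functions gives coordinates $z=(\xi,\eta)\in\R^d\times Y$ in which
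$$W^u_{loc}=\{\eta=0\},\qquad W^s_{loc}=\{\xi=0\}.$$
In adapted norms, on a small box $\mathcal B=\{|\xi|\leq\delta,\ |\eta|\leq\delta\}$ we have
\begin{equation}\label{eq:box}
|\pi_\xi f(z)|\geq\kappa^{-1}|\xi|,\qquad |\pi_\eta f(z)|\leq\kappa|\eta|,\qquad \kappa<1.
\end{equation}
When several saddles on distinct periodic orbits are considered, we take each box so small that it meets these orbits only at its centre. We write $f$ for the return map of whichever saddle is meant.

We use Shilnikov's boundary value problem \cite{Sh}. Given $m\geq1$, $|\eta_0|\leq\delta$ and $|\xi_m|\leq\delta$, there is exactly one orbit $z_t=(\xi_t,\eta_t)$, $0\leq t\leq m$, of $f$ in $\mathcal B$ with these data. It depends continuously on them. This follows from the contraction principle, by solving for $\xi$ backward and for $\eta$ forward. By (\ref{eq:box}),
\begin{equation}\label{eq:cross}
|\xi_t|\leq\delta\kappa^{m-t},\qquad|\eta_t|\leq\delta\kappa^t.
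\end{equation}
We write $\xi_0=a_m(\eta_0,\xi_m)$ and $\eta_m=b_m(\eta_0,\xi_m)$.

\subsection{Crossings}

\begin{definition}
Let $p,p'$ be saddles with the same $d$. A \emph{crossing} from $p$ to $p'$ is a Poincar\'e map $g$ between their sections with a marked point $(\xi^-,0)$, $0<|\xi^-|<\delta$, such that
\begin{itemize}
\item $g(\xi^-,0)=(0,\eta^+)$ with $|\eta^+|<\delta$,
\item $\xi^-$ is an isolated zero of $F_g(\xi):=\pi_\xi g(\xi,0)$ with nonzero local degree.
\end{itemize}
This degree is the \emph{index} of the crossing. If $d=1$, the multiplicity of the zero is a finite odd number, called the \emph{order} of the crossing.
\end{definition}

The full trajectory through the marked point is a connecting orbit, and we call such orbits \emph{topologically transverse}. The maps $fg$ and $gf$ are crossings with the same trajectory, so $\xi^-$ and $\eta^+$ can be made as small as we wish.

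\begin{lemma}\label{lem:shadow}
Fix finitely many crossings. For every small $r>0$ there is $m_0$ with the following property. Let $(g_i)$ be a finite or infinite sequence of these crossings, each ending at the saddle where the next one starts, and let $m_i\geq m_0$. Then there are points
$$z_i\in V_i:=\{|\xi-\xi^-_i|\leq r,\ |\eta|\leq r\},\qquad z_{i+1}=f^{m_i}g_i(z_i),$$
such that the intermediate iterates of $f$ stay in the boxes. If there is a first index, then $z_i\in W^u_{loc}$ for it. If there is a last index, then $g_i(z_i)\in W^s_{loc}$ for it. For periodic data $(z_i)$ can be chosen periodic.

In a smooth family of equations, the same $r$ and $m_0$ serve for all nearby parameters.
\end{lemma}

\textbf{Proof:}
Take $r$ so small that $V_i$ and $g_i(V_i)$ lie well inside the boxes, $g_i$ is compact and Lipschitz on $V_i$, and $\xi_i^-$ is the only zero of $F_{g_i}$ with $|\xi-\xi_i^-|\leq r$. For a finite or periodic sequence and $t\in[0,1]$ consider the following equations for $z_i=(\xi_i,\eta_i)\in V_i$:
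$$
\pi_\xi g_i(z_i)=t\,a_{m_i}(\pi_\eta g_i(z_i),\xi_{i+1}),\qquad
\eta_{i+1}=t\,b_{m_i}(\pi_\eta g_i(z_i),\xi_{i+1}).
$$
In the finite case we add $\eta_i=0$ for the first index and $\pi_\xi g_i(z_i)=0$ for the last. This system has the form identity minus a compact map.

By (\ref{eq:cross}), each solution satisfies $|\eta_i|+|F_{g_i}(\xi_i)|\leq C\kappa^{m_0}$. For large $m_0$, independent of the sequence, there is therefore no solution on the boundary of $\prod V_i$. For $t=0$ the Leray--Schauder degree is the product of the indices, which is not zero. Hence there is a solution for $t=1$, and it is the required orbit. Infinite sequences are obtained by a diagonal limit, since each $z_i$ ranges over a compact set.

We have used only (\ref{eq:cross}), a Lipschitz bound for $g_i$, a lower bound for $|F_{g_i}|$ on a sphere and the degree on that sphere. All of these persist under perturbation.
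\qed

\begin{theorem}\label{thm:chaos}
Assume that there is a crossing from a saddle to itself, or that there are crossings in both directions between two saddles. Let $\mathcal A$ be the closure of the union of the trajectories given by Lemma~\ref{lem:shadow}. Then $\mathcal A$ is compact and invariant. It contains infinitely many geometrically different connecting orbits for each ordered pair of the saddles, and periodic orbits with arbitrarily large minimal periods. Its entropy is at least some $c>0$. The same holds, with the same $c$, for nearby parameters in a smooth family.
\end{theorem}

\textbf{Proof:}
Compactness follows from boundedness and smoothing. Let $Z$ be the union of the periodic orbits of the saddles. For small $r$ the sets $V_i$ are at distance at least $d_0>0$ from $Z$. Finite sequences give connecting orbits of every type. For such an orbit the set $\{t:\mathrm{dist}(u(t),Z)\geq d_0\}$ is bounded, and its diameter tends to infinity with $m_1$. Thus infinitely many of these orbits are different. By (\ref{eq:cross}), a periodic trajectory with large $m_1$ stays at distance less than $d_0$ from $Z$ for a long time, but not forever. So its minimal period is large.

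For the entropy, fix the sequence of crossings and let $m_1,\dots,m_n$ run over $\{m_0,m_0+1\}$. We get $2^n$ trajectories of duration at most $Cn$. Suppose two of them stay $\varepsilon$-close during this time. As long as they use the same Poincar\'e maps, their hitting times and hitting points differ by at most $C\varepsilon$. Indeed, if this holds at one step, then the next hitting times differ by a small amount, and transversality improves that difference to $C\varepsilon$ again.

At the first $i$ where the numbers $m_i$ differ we obtain points $z,z'$ with $|z-z'|\leq C\varepsilon$, $z\in V_{i+1}$ and $f(z')\in V_{i+1}$. For small $r$ and $\varepsilon$ this contradicts (\ref{eq:box}). Hence the trajectories are $\varepsilon$-separated and the entropy is at least $C^{-1}\log2$. All constants are locally uniform in the parameter.
\qed

\section{Results about the KS equation}\label{sec:KS}

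\subsection{The computer-assisted input}

We first state what is taken from \cite{WZ1,WZ2}. The $h$-sets used there are compact subsets of sections in $H$. In affine coordinates each has the form $K=[-1,1]\times C_K$ with $C_K$ convex. We call $\{\pm1\}\times C_K$ the \emph{faces} of $K$. From a covering relation $K\cover{h}K'$ we need only the following consequence of its definition. The image $h(K)$ lies in $\R\times C_{K'}$, one face of $K$ is mapped into $(1,\infty)\times C_{K'}$, and the other into $(-\infty,-1)\times C_{K'}$.

Below, $\|\cdot\|_\infty$ is the supremum of the moduli of the Fourier coefficients.

\begin{lemma}{\rm\cite[Lemmas 6 and 7, Table 1, Appendix B]{WZ2}}\label{lem:input}
Let $\nu=\nu_0$. There are $h$-sets $N^1,N^2$, a loop of covering relations through each of them, and chains of covering relations from $N^1$ to $N^2$ and from $N^2$ to $N^1$. All maps are Poincar\'e maps. The loops contain points $p_j\in N^j$, fixed by the compositions $f_j$ around the loops, which lie on the two distinct orbits $u^j$.

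Each set $K$ in the loops carries a function $Q_K(v)=q_Kv_1^2-|v'|_K^2$, where $v=(v_1,v')$, $q_K>0$, and $|\cdot|_K$ is a norm equivalent to $\|\cdot\|_\infty$. There is $\varepsilon>0$ such that for each relation $K\cover{h}K'$ in the loops, all $z,z'\in K$ and all $v$ tangent to the section,
\begin{eqnarray}
Q_{K'}(h(z)-h(z'))-Q_K(z-z')&\geq&\varepsilon\|z-z'\|_\infty^2,\label{eq:cone}\\
Q_{K'}(Dh(z)v)-Q_K(v)&\geq&\varepsilon\|v\|_\infty^2.\label{eq:dcone}
\end{eqnarray}
\end{lemma}

The uniform inequalities (\ref{eq:cone})--(\ref{eq:dcone}) are what the verification of the cone conditions in \cite{WZ2} provides. From bounds on $Dh$ over $K$, Appendix~B of that paper estimates the left-hand sides from below by $a\|v_x\|^2-2c\|v_x\|\|v_y\|+d\|v_y\|^2$. Here $v_x$ and $v_y$ are the leading part and the tail of $v$, or of $z-z'$. Table~1 there gives $a>0$ and $ad>c^2$ for all six relations.

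\subsection{From covering relations to crossings}

The $h$-sets have empty interior in their sections. The next lemma replaces them by objects that are clearly stable under perturbation.

\begin{lemma}\label{lem:base}
There are a compact interval $\mathcal I$ with $\nu_0$ in its interior and constants $\ell_0,B$ such that the points $p_1,p_2$ continue analytically to saddles with $d=1$ for $\nu\in\mathcal I$. For all $\nu\in\mathcal I$ and $i,j\in\{1,2\}$ there is a crossing from $p_i$ to $p_j$ of order at most $\ell_0$ whose trajectory satisfies $\sup_{t,x}|u|<B$.
\end{lemma}

\textbf{Proof:}
Let first $\nu=\nu_0$. Fix $j$ and put $Q=Q_{N^j}$.

\emph{Hyperbolicity.} By (\ref{eq:dcone}), the compact operator $L=Df_j(p_j)$ satisfies $Q(Lv)\geq Q(v)+\varepsilon\|v\|^2_\infty$. An eigenvalue on the unit circle would give a real orbit $L^nv$ in a compact set not containing $0$. Then $Q$ would be unbounded on this set, which is impossible. Letting $n\to\pm\infty$ we see that $Q\leq0$ on the stable subspace and $Q>0$ on nonzero unstable vectors. The first fact shows that the unstable subspace is nontrivial. The second shows that it meets $\{v_1=0\}$ only at $0$. So $d=1$.

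\emph{The unstable curve.} Call an orbit of $f_j$ a \emph{loop orbit} if it passes through all $h$-sets of the loop at each step. For two loop orbits the sequence $Q(z_n-z'_n)$ is bounded and, by (\ref{eq:cone}), nondecreasing. Thus $z_n-z'_n\to0$ in each time direction in which both orbits are infinite, and for backward orbits
$$Q(z_0-z'_0)\geq\varepsilon\sum_{n<0}\|z_n-z'_n\|_\infty^2.$$
It follows that the only full loop orbit is $p_j$, and that a backward loop orbit is determined by the first coordinate $x\in[-1,1]$ of $z_0$. By compactness there is $n_0$ such that, for every loop orbit $z_{-n_0},\dots,z_{n_0}$, the point $z_0$ is interior to the box $\mathcal B_j$.

If $K\cover{h}K'$, then every path in $K$ joining its faces has a subpath whose image lies in $K'$ and joins the faces of $K'$. Iterating this and using compactness, we find that every $x\in[-1,1]$ belongs to a backward loop orbit. By uniqueness this orbit depends continuously on $x$. Let $\omega_j(x)$ be its point at time $-n_0$. Then $\omega_j$ is an injective path in $W^u_{loc}$ through $p_j$. The point $p_j$ is not on a face, because faces are mapped out of the next $h$-set. Hence the $\xi$-coordinates of $\omega_j(-1)$ and $\omega_j(1)$ have opposite signs.

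\emph{The crossing.} Take $n_0$ good for both loops. Let $h$ be the composition along a chain from $N^i$ to $N^j$. If $i=j$, we use a chain that goes to the other loop, makes $2n_0$ turns there and comes back. The path property gives nested intervals $I_n\subset[-1,1]$ such that $f_j^nhf_i^{n_0}\omega_i(I_n)$ joins the faces of $N^j$ and the last $n$ steps are loop orbits. During the steps from $n_0$ to $n-n_0$ these orbits lie in $\mathcal B_j$.

Consider the two orbits coming from the endpoints of $I_n$. By compactness and uniqueness of backward orbits, their points at step $n-n_0$ tend to $\omega_j(\pm1)$ as $n\to\infty$. For large $n$ their $\xi$-coordinates thus have opposite signs. In the box, $f_j$ multiplies $\xi$ by a factor of constant sign, so the signs are opposite at step $n_0$ as well.

Therefore, for $g=f_j^{n_0}hf_i^{n_0}$, the analytic function $F_g$ takes both signs on the interval $\omega_i(I_n)$. It has there a zero $\xi^-$ of finite odd order. Moreover $\xi^-\neq0$, since the trajectory enters the box of the other saddle.

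Saddles, their local manifolds and the functions $F_g$ depend analytically on $\nu$. Near $\xi^-$ both the change of sign and the non-vanishing of a fixed derivative persist. This gives $\mathcal I$, $\ell_0$ and $B$.
\qed

\subsection{Proof of Theorem~\ref{thm:all}}

Apply Lemma~\ref{lem:shadow} and Theorem~\ref{thm:chaos} to the crossings between $p_1$ and $p_2$ at $\nu_0$. After shrinking $\mathcal I$ we get all assertions for $\nu\in\mathcal I$, with uniform constants.

If $U$ solves (\ref{eq:KS}) with parameter $\nu'$ and $k$ is a positive integer, then
\begin{equation}\label{eq:scale}
u(t,x)=kU(k^2t,kx)
\end{equation}
solves (\ref{eq:KS}) with parameter $\nu=\nu'/k^2$. This injective linear map preserves (\ref{eq:bc}) and multiplies entropy by $k^2=\nu'/\nu$. So the assertions hold for $\nu\in k^{-2}\mathcal I$.

Write $\mathcal I=[\nu_-,\nu_+]$ and fix any integer $k_0\geq1$. The intervals $k^{-2}\mathcal I$ and $(k+k_0)^{-2}\mathcal I$ overlap once $(1+k_0/k)^2\leq\nu_+/\nu_-$. Hence for some $\nu_*>0$
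\begin{equation}\label{eq:coverall}
(0,\nu_*]\subset\bigcup_{k\equiv1\ (\mathrm{mod}\ k_0)}k^{-2}\mathcal I,
\end{equation}
and the theorem follows.
\qed

\subsection{Proof of Theorem~\ref{thm:robust}}

Put
$$P(q)=q^2-\nu q^4,\qquad D=-i\partial_x,\qquad D_\theta=\theta+D.$$
Let $X$ be the space of complex $2\pi$-periodic functions of class $H^1$. A Bloch wave $e^{i\theta x}w$ with $w\in X$ solves the variational equation along a solution $U$ in $H$ if and only if
\begin{equation}\label{eq:bloch}
w_t=P(D_\theta)w+2iD_\theta(Uw).
\end{equation}
If $U$ has period $T$ in time, the time-$T$ map of (\ref{eq:bloch}) is a compact operator $M(\theta)$, holomorphic in $\theta\in\mathbb C$. Its nonzero eigenvalues, counted with algebraic multiplicity, are the \emph{multipliers at $\theta$}. By smoothing they are the same in $X$ and in $L^2$.

The following result is proved in Sections~\ref{sec:var} and~\ref{sec:hom}.

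\begin{theorem}\label{thm:normal}
After shrinking $\mathcal I$, there are a finite set $\mathcal T_0\subset[0,\frac12]$ and a constant $C$ with the following property. Let $j\in\{1,2\}$ and let $\mathcal T\subset[0,\frac12]\setminus\mathcal T_0$ be finite. Then for all but finitely many $\nu\in\mathcal I$:
\begin{enumerate}
\item for $\theta\in\mathcal T$, the orbit of $p_j$ has no multiplier at $\theta$ on the unit circle and at most $C$ outside it;
\item there are infinitely many crossings from $p_j$ to itself, with different trajectories, along which (\ref{eq:bloch}) has no nonzero solution bounded on $\R$ for any $\theta\in\mathcal T$.
\end{enumerate}
\end{theorem}

At $\nu_0$ the unstable eigenvalue of $Df_j(p_j)$ is a multiplier at $\theta=0$. By continuity we may assume that there is a multiplier outside the unit circle for all $\nu\in\mathcal I$ and $0\leq\theta\leq\theta_1$, where $0<\theta_1<\frac12$.

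Let $k_0$ be an even multiple of the denominators of all rational points of $\mathcal T_0$. If $k\equiv1\pmod{k_0}$, then $k$ is odd and the set
$$\mathcal T_k=\{a/k:\ 1\leq a\leq(k-1)/2\}$$
is disjoint from $\mathcal T_0$. Let $\mathcal N_k\subset\mathcal I$ be the finite set excluded by Theorem~\ref{thm:normal} for $\mathcal T_k$ and $j=1,2$. Take $\nu_*$ from (\ref{eq:coverall}) and put $\mathcal N=(0,\nu_*]\cap\bigcup_kk^{-2}\mathcal N_k$. This set can accumulate only at $0$.

Let $\nu\in(0,\nu_*]\setminus\mathcal N$ and choose $k\equiv1\pmod{k_0}$ with $\nu'=k^2\nu\in\mathcal I$. The map (\ref{eq:scale}) identifies our system on the whole of $H$ with the KS equation with parameter $\nu'$ on the space $H_k$ of odd $2\pi k$-periodic functions. We work in $H_k=H\oplus H^\perp$, where $H^\perp$ is spanned by the modes with non-integer frequency. We extend the sections by adding $H^\perp$.

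The variational equation along a solution in $H$ preserves this splitting. The map
$$(w_\theta)_{\theta\in\mathcal T_k}\mapsto\sum_\theta\left(e^{i\theta x}w_\theta(x)-e^{-i\theta x}w_\theta(-x)\right)$$
identifies the direct sum of the equations (\ref{eq:bloch}) with the complexified variational equation on $H^\perp$. Thus $p_j$ is a saddle in $H_k$, and the number of its unstable multipliers lies between $\theta_1k$ and $1+Ck$. This proves the first assertion.

Write the unstable coordinates in $H_k$ as $(\xi,\zeta)$, where $\xi\in\R$ belongs to $H$ and $\zeta$ to $H^\perp$. The local manifolds in $H$ are the intersections of those in $H_k$ with $H$. Their tangent spaces are characterized by the decay of solutions of the variational equation. Hence at points of $H$ the derivative of the coordinate change preserves the splitting.

Let $g$ be a crossing from Theorem~\ref{thm:normal}, with $\xi^-$ and $\eta^+$ small. Regard $g$ as a Poincar\'e map in $H_k$, and let $(F_1,F_2)(\xi,\zeta)$ be its unstable coordinates on $W^u_{loc}$. Since $H$ is invariant,
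$$F_1(\xi,0)=F_g(\xi),\qquad F_2(\xi,\zeta)=K(\xi,\zeta)\zeta$$
with a continuous square matrix $K$. A nonzero vector in the kernel of $K(\xi^-,0)$ would give a solution in $H^\perp$ tangent to both invariant manifolds, and so bounded on $\R$. Therefore $K(\xi^-,0)$ is invertible. Near $(\xi^-,0)$ the homotopy
$$\left(F_1(\xi,t\zeta),\ K(\xi^-+t(\xi-\xi^-),t\zeta)\zeta\right),\qquad t\in[0,1],$$
vanishes only at that point. For $t=0$ it is a product map of degree $\pm1$. So $g$ is a crossing in $H_k$ with index $\pm1$, which is the second assertion. The third follows from Theorem~\ref{thm:chaos}, applied to this crossing and to the family with parameter $\varepsilon$.
\qed

\section{The variational equation along periodic orbits}\label{sec:var}

In this section $U(t,x)$ is real, smooth, odd and $2\pi$-periodic in $x$, and $|U|\leq B$. For real $\theta$ equation (\ref{eq:bloch}) commutes with $w(x)\mapsto\overline{w(-x)}$, so the multipliers at $\theta$ are symmetric under complex conjugation. Also, $M(\theta+1)$ is similar to $M(\theta)$.

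\subsection{Spectral gaps}

\begin{definition}
A number $\gamma\in\R$ is a \emph{gap at $\theta$} if
$$|\gamma-\re P(\theta+j)|\geq4B|\theta+j|+1\qquad\text{for all }j\in\Z.$$
\end{definition}

\begin{lemma}\label{lem:gap}
Let $\gamma$ be a gap at $\theta$. Then (\ref{eq:bloch}) has no nonzero solution with $e^{-\gamma t}w\in L^2(\R\times(-\pi,\pi))$. If $U$ has period $T$, then there is no multiplier on the circle $|\mu|=e^{\gamma T}$, and the number of multipliers outside it is $\#\{j:\re P(\theta+j)>\gamma\}$.
\end{lemma}

\textbf{Proof:}
The Fourier transform of $v=e^{-\gamma t}w$ in $(t,x)$ satisfies
$$(i\omega+\gamma-P(\theta+j))\,\widehat v=2i(\theta+j)\,\widehat{Uv}.$$
Hence $\|v\|\leq\frac1{2B}\|Uv\|\leq\frac12\|v\|$ in $L^2$, so $v=0$. A multiplier $e^{(\gamma+i\omega_0)T}$ is excluded in the same way, using the Fourier series of the periodic function $e^{-(\gamma+i\omega_0)t}w$. This applies to $sU$ for all $s\in[0,1]$. So the number of multipliers outside the circle is the same as for $U=0$.
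\qed

\subsection{Multipliers for large complex $\theta$}

From now on $U\neq0$ has period $T$. We let $\tau\to\infty$ along the sequence defined by $6\tau^2+1/\nu\in\Z$, and put $\theta_\tau=\frac14+i\tau$.

\begin{lemma}\label{lem:wkb}
For every $K\geq2$ there is a function $R(q)=\sum_{n=2}^KR_nq^{-n}$ with $R_2>0$ such that the following holds. For large $\tau$ and $\theta\in\theta_\tau+[0,\tau^{-2}]$, the multipliers at $\theta$ are simple and are given by
$$\exp T\left(P(\theta+j)+R(\theta+j)+O(\tau^{-K})\right),\qquad j\in\Z,$$
one for each $j$. The error is uniform in $j$ and $\theta$.
\end{lemma}

\textbf{Proof:}
We look for $T$-periodic functions
$$w=1+\sum_{n=2}^{K+3}w_n(t,x)q^{-n},\qquad h=\sum_{n=1}^Kh_n(t)q^{-n},$$
where each $w_n$ has zero mean in $x$, such that
\begin{equation}\label{eq:wkb}
(P(q+D)-P(q))w+2i(q+D)(Uw)-w_t-hw
\end{equation}
contains only powers $q^{-n}$ with $n>K$. The coefficients of $q^1$ and $q^0$ vanish if
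$$4\nu Dw_2=2iU,\qquad w_3=-\frac{iU}{4\nu}.$$
This is possible because $U$ has zero mean. For $n\geq1$ the coefficient of $q^{-n}$ prescribes $4\nu Dw_{n+3}+h_n$ in terms of functions already found. This determines both $h_n$ and $w_{n+3}$. Taking the mean $\langle\cdot\rangle$ of (\ref{eq:wkb}) in $x$ gives $h_n=2i\langle Uw_{n+1}\rangle$. Therefore
$$h_1=4\nu\langle w_2Dw_2\rangle=0,\qquad h_2=\frac{\langle U^2\rangle}{2\nu}.$$
Let $R$ be the time average of $h$. Then $R_2>0$.

Since $\|D_\theta^{-1}\|\leq1/\tau$, the $T$-periodic operator
$$W(t)=\Big(\Id+\sum_nw_n(t,\cdot)D_\theta^{-n}\Big)\exp\int_0^t\big(h(s,D_\theta)-R(D_\theta)\big)ds$$
equals $\Id+O(\tau^{-2})$ on $L^2$ and on $H^4$. Apply (\ref{eq:wkb}) with $q=\theta+j$ to each mode $e^{ijx}$. We find that $W(t)y$ solves (\ref{eq:bloch}) if and only if
$$y_t=(P+R)(D_\theta)y+\mathcal E(t)y,$$
where $\mathcal E$ is periodic and $\|\mathcal E\|_{L^2\to L^2}\leq C\tau^{-K}$. Replace $\mathcal E$ by $s\mathcal E$ with $s\in[0,1]$. The Fourier series argument of Lemma~\ref{lem:gap} shows that every multiplier is $e^{Tz}$, with $z$ within $C\tau^{-K}$ of some $(P+R)(\theta+j)$.

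It remains to show that the numbers $\re P(\theta+j)$ are at mutual distances at least $c\tau$. The multipliers are then confined to disjoint annuli, and by the homotopy in $s$ each annulus contains exactly one. For $j\neq j'$ put $\alpha=\re\theta+j$ and $\alpha'=\re\theta+j'$. Then
\begin{equation}\label{eq:diff}
\re P(\alpha+iy)-\re P(\alpha'+iy)=\nu(\alpha'^2-\alpha^2)\left(\alpha^2+\alpha'^2-6y^2-1/\nu\right),
\end{equation}
where now $y=\tau$. The first bracket has modulus at least $(|j|+|j'|)/4$. The second has modulus at least $\tau^2$ unless $\tau\leq|j|+|j'|\leq10\tau$. In that range it is within $O(1/\tau)$ of the set $\frac18+\frac12\Z$, so its modulus is at least $\frac1{16}$. This proves the claim.
\qed

\subsection{Multiplicative independence}

\begin{theorem}\label{thm:indep}
Let $\mu_1,\dots,\mu_r$ be holomorphic functions on a disc. Assume that for each $\theta$ their values are multipliers at $\theta$, none listed more often than its multiplicity. If $e\in\Z^r$ and the function $\mu_1^{e_1}\cdots\mu_r^{e_r}$ is constant, then $e=0$.
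\end{theorem}

The theorem is false for $U=0$, because the fifth difference of $P$ vanishes. The proof must therefore detect the small term $R$.

\textbf{Proof:}
Denote the constant by $\beta$. Put $a=r^2+r+7$ and $K=a+(r+4)(a+r+5)$, and take $R$ from Lemma~\ref{lem:wkb}.

\emph{Step 1: continuation.} After shrinking the disc and shifting it by an integer, we may assume that it lies in the strip $|\re\theta|<\rho$ with $\frac14<\rho<\frac12$, and that the $\mu_i$ are bounded away from $0$. Let
$$J=\lceil10\tau\rceil,\qquad\Omega=\{|\re\theta|<\rho,\ |\im\theta|<2\tau\},\qquad\gamma(\theta)=\re P(J+\tfrac12+i\,\im\theta).$$
By the identity (\ref{eq:diff}), $|\gamma(\theta)-\re P(\theta+j)|\geq c(J+|j|)^3$ on $\Omega$. So for large $\tau$ the number $\gamma(\theta)$ is a gap, and exactly $2J+1$ multipliers lie outside the corresponding circle. On the original disc they include $\mu_1,\dots,\mu_r$.

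Form the product of $\tilde\mu_1^{e_1}\cdots\tilde\mu_r^{e_r}-\beta$ over all ordered selections of $r$ of these $2J+1$ multipliers. It is a symmetric Laurent polynomial in them, hence holomorphic on $\Omega$. It vanishes on the disc, hence on $\Omega$.

By Lemma~\ref{lem:wkb}, for each $s\in[0,\tau^{-a}]$ there are therefore distinct integers $j_1,\dots,j_r\in[-J,J]$ and an integer $|n|\leq C\tau^4$ such that
\begin{equation}\label{eq:approx}
\Big|\sum_{i=1}^re_i\,(P+R)(\theta_\tau+s+j_i)-\frac{\log\beta+2\pi n\sqrt{-1}}{T}\Big|\leq C\tau^{-K}.
\end{equation}

\emph{Step 2: removing $P$.} There are at most $C\tau^{r+4}$ choices of $(j_1,\dots,j_r,n)$. One of them serves for a set of $s$ of measure at least $c\tau^{-a-r-4}$. This set contains $r+5$ points at mutual distances at least $\tau^{-a-r-5}$.

Take divided differences of order $m$ at these points in (\ref{eq:approx}), for $5\leq m\leq r+4$. They annihilate $P$ and the constant, and by the choice of $K$ they are $O(\tau^{-a})$. A divided difference of order $m$ is an average of the $m$-th derivative divided by $m!$. The derivatives of $R$ are bounded for $|q|\geq1$, and the interval has length $\tau^{-a}$. Hence
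\begin{equation}\label{eq:der}
\Big|\sum_{i=1}^re_iR^{(m)}(\theta_\tau+j_i)\Big|\leq C\tau^{-a},\qquad m=5,\dots,r+4.
\end{equation}

\emph{Step 3: a Vandermonde estimate.} Put $z_i=(\theta_\tau+j_i)/\tau$ and $R_\tau(z)=\tau^2R(\tau z)$. The points $z_i$ lie on the segment $\im z=1$, $|\re z|\leq11$, at mutual distances at least $1/\tau$. The functions $R_\tau$ converge to $R_2z^{-2}$, locally uniformly in the upper half-plane. The quotient
$$\det\left[R_\tau^{(m)}(z_i)\right]_{5\leq m\leq r+4,\ 1\leq i\leq r}\Big/\prod_{i<i'}(z_i-z_{i'})$$
is, up to sign, a determinant of divided differences. So it converges, uniformly for $z_i$ on the segment, to the same quotient for $R_2z^{-2}$. By Vandermonde's formula the limit is a nonzero constant times $\prod z_i^{-r-6}$.

The matrix has bounded entries, so its inverse has norm at most $C\tau^{r^2}$. By (\ref{eq:der}) it maps $e$ to a vector of size $O(\tau^{r+6-a})$. Thus $|e|\leq C/\tau$, and $e=0$.
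\qed

\subsection{Absence of resonances}

Let now $U$ be the periodic solution through $p=p_j$ for $\nu\in\mathcal I$, and let $T$ be its return time. Take $\ell_0$ and $B$ from Lemma~\ref{lem:base} and put $L=\ell_0!$. Let $\lambda$ be the unstable eigenvalue of $Df(p)$, which is real, and let $\sigma_1,\sigma_2,\dots$ be the nonzero stable ones. Denote by $\mathcal S\subset(0,1)$ the multiplicative semigroup generated by $|\lambda|^{-1/L}$ and all $|\sigma_i|$. It accumulates only at $0$. We order the multipliers at $\theta$ so that $|\mu_1|\geq|\mu_2|\geq\cdots$.

\begin{definition}
A pair $(\nu,\theta)\in\mathcal I\times[0,\frac12]$ is \emph{non-resonant} if there is a gap $\gamma<0$ at $\theta$, with $N$ multipliers outside the circle $|\mu|=e^{\gamma T}$, such that
\begin{description}
\item[R1:] no multiplier has modulus $1$;
\item[R2:] if $i_1,\dots,i_N\leq N$, $b\in\mathcal S\cup\{1\}$ and
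$$|\mu_{i_1}\cdots\mu_{i_N}|=b\,|\mu_{j_1}\cdots\mu_{j_N}|,$$
then $b=1$ and $j_1,\dots,j_N\leq N$.
\end{description}
\end{definition}

Indices may be repeated. Multiplying both sides by a power of $|\mu_1|$, we see that \textbf{R2} also holds for products of $n\leq N$ factors.

\begin{lemma}\label{lem:nonres}
After shrinking $\mathcal I$, there is a finite set $\mathcal T_0$ such that for each $\theta\in[0,\frac12]\setminus\mathcal T_0$ the pair $(\nu,\theta)$ is non-resonant for all but finitely many $\nu\in\mathcal I$. The numbers $N$ are uniformly bounded.
\end{lemma}

\textbf{Proof:}
By compactness it suffices to work near one point $(\nu_0,\theta_0)$. If $q$ is real, large and at distance at least $\frac14$ from $\pm\theta_0+\Z$, then $q^2-\nu_0q^4$ is a gap for all $(\nu,\theta)$ near this point. Choose such a gap $\gamma<0$, with $N$ multipliers outside its circle. Choose a second one $\gamma'<\gamma$, with $N'$ multipliers outside its circle, so that $e^{\gamma'T}|\mu_1|^{N-1}<e^{N\gamma T}$.

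Near $(\nu_0,\theta_0)$, the equality in \textbf{R2} now forces $j_1,\dots,j_N\leq N'$ and $b>b_0$ for some fixed $b_0>0$. We may assume that no $\sigma_i$ has modulus $b_0$. Then $b^{2L}$ is a product of at most $n_1$ factors, for some fixed $n_1$, taken from $\lambda^{-1}$ and the $\sigma_i$ with $|\sigma_i|>b_0$. Let $\beta$ run over the list of all such products, including the empty one. Define
$$\Phi(\nu,\theta)=\prod_\beta\ \prod_{e\in\Z^{N'},\ 0<\max|e_i|\leq2LN}\left(\mu_1^{e_1}\cdots\mu_{N'}^{e_{N'}}-\beta\right).$$
This expression is symmetric in the $\mu_i$ and in the $\sigma_i$, so it is analytic.

If \textbf{R1} or \textbf{R2} fails, then $\Phi=0$. For \textbf{R1}, use $\mu\bar\mu=1$ and the fact that $\bar\mu$ is a multiplier. For \textbf{R2}, raise the equality to the power $2L$ and write $|\mu|^2=\mu\bar\mu$. The resulting vector $e$ is nonzero if $b\neq1$. It is also nonzero if some index exceeds $N$, since the corresponding component is then negative.

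The function $\Phi(\nu_0,\cdot)$ does not vanish identically. Otherwise one factor would vanish on a disc where $\mu_1,\dots,\mu_{N'}$ can be labelled holomorphically, contrary to Theorem~\ref{thm:indep}. So it has finitely many zeros near $\theta_0$, and we put them into $\mathcal T_0$. For any other $\theta$ the analytic function $\Phi(\cdot,\theta)$ is nonzero at $\nu_0$. It therefore has finitely many zeros in a compact interval around $\nu_0$ that does not depend on $\theta$.
\qed

\section{The variational equation along homoclinic orbits}\label{sec:hom}

Fix $\nu\in\mathcal I$ and $p=p_j$. Consider the crossings in $H$ from $p$ to itself whose trajectories satisfy $\sup|u|<B$. Let $\ell\leq\ell_0$ be the smallest of their orders, and let $\mathcal G$ be the set of those that have order $\ell$.

\begin{theorem}\label{thm:excursions}
Assume that $(\nu,\theta)$ is non-resonant for every $\theta$ in a finite set $\mathcal T$. Then $\mathcal G$ contains infinitely many crossings, with different trajectories, along which (\ref{eq:bloch}) has no nonzero bounded solution for any $\theta\in\mathcal T$.
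\end{theorem}

Together with Lemma~\ref{lem:nonres}, applied to both saddles, this proves Theorem~\ref{thm:normal}.

The idea is to attach an invertible matrix to each crossing. Bounded solutions are excluded if a certain minor of it is nonzero. Joining two excursions corresponds, asymptotically, to multiplying the matrices, and a principal minor cannot vanish on all powers of an invertible matrix.

\subsection{The matrix of a crossing}

Fix $\theta\in\mathcal T$ and the corresponding $\gamma$ and $N$. For a Poincar\'e map $g$, let $A_g(z)$ be the evolution operator of (\ref{eq:bloch}) along the trajectory from $z$ to $g(z)$. It is compact and analytic in $z$. Put $A=A_f$ and $M=A(0)$. Let $E$ be the spectral subspace of $M$ for $\mu_1,\dots,\mu_N$, with spectral projection $\Pi$, and let $M_E=M|_E$. By \textbf{R2} the sets
$$\mathcal M_0=\{|\mu_i|:i\leq N\},\qquad\mathcal M_1=\{|\mu_i|:i>N\}\cup\{b|\mu_i|:b\in\mathcal S,\ i\geq1\}$$
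are disjoint. We write $f\xi$ and $f\eta$ for the restrictions of $f$ to the local manifolds.

\begin{lemma}\label{lem:jost}
There are analytic maps $J^u\colon W^u_{loc}\to\Lin(E,X)$ and $J^s\colon W^s_{loc}\to\Lin(X,E)$ such that $J^u(0)$ is the inclusion, $J^s(0)=\Pi$, and
\begin{equation}\label{eq:jost}
A(\xi,0)J^u(\xi)=J^u(f\xi)M_E,\qquad J^s(f\eta)A(0,\eta)=M_EJ^s(\eta).
\end{equation}
\end{lemma}

\textbf{Proof:}
We follow Poincar\'e's linearization method. Let $\Sigma$ be the stable part of $Df(p)$. To find the Taylor terms of degree $n\geq1$ we must invert the operators
$$J\mapsto MJ-\lambda^nJM_E,\qquad J\mapsto J(\Sigma\,\cdot,\dots,\Sigma\,\cdot)M-M_EJ.$$
The second acts on $n$-linear maps and commutes with permutations of their arguments. Each is a polynomial in commuting operators, so its spectrum is contained in the set of values of this polynomial on their spectra. None of these values is $0$, because $\mathcal M_0\cap\mathcal M_1=\emptyset$.

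So there are polynomials $\tilde J^u,\tilde J^s$ that satisfy (\ref{eq:jost}) up to an error of any order $n$. Consider the sequences
\begin{gather*}
A(f^{-1}\xi,0)\cdots A(f^{-m}\xi,0)\,\tilde J^u(f^{-m}\xi)M_E^{-m},\\
M_E^{-m}\tilde J^s(f^m\eta)\,A(0,f^{m-1}\eta)\cdots A(0,\eta).
\end{gather*}
On complex neighbourhoods of $0$ their increments are $O((C\kappa^n)^m)$, with $C$ and $\kappa<1$ independent of $n$. For large $n$ they converge to solutions of (\ref{eq:jost}). These equations extend the solutions along the local manifolds.
\qed

For $g\in\mathcal G$ define
$$S(g)=J^s(\eta^+)\,A_g(\xi^-,0)\,J^u(\xi^-)\in\Lin(E,E).$$
By (\ref{eq:jost}), $S(fg)=M_ES(g)$ and $S(gf)=S(g)M_E$. Let $E^u\subset E$ be the spectral subspace for $|\mu|>1$, with spectral projection $\Pi^u$.

\begin{lemma}\label{lem:S}
The operator $S(g)$ is invertible. If $\det(\Pi^uS(g)|_{E^u})\neq0$, then (\ref{eq:bloch}) has no nonzero bounded solution along the trajectory of $g$.
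\end{lemma}

\textbf{Proof:}
Each $v\in E\setminus\{0\}$ defines a nonzero solution $w$ on $\R$, whose values at the past hitting times are $J^u(f^{-m}\xi^-)M_E^{-m}v$. Its values $v_m$ at the future hitting times satisfy
\begin{equation}\label{eq:future}
J^s(f^m\eta^+)v_m=M_E^mS(g)v.
\end{equation}
The hitting times are $\pm mT+O(1)$. As $|\mu_N|>e^{\gamma T}$, the function $e^{-\gamma t}w$ decays exponentially for $t\to-\infty$.

Suppose $S(g)v=0$. Since $J^s(f^m\eta^+)\to\Pi$, we get $\Pi v_m=o(|v_m|)$. Hence $v'_m=(\Id-\Pi)v_m$ satisfies $v'_{m+1}=Mv'_m+o(|v'_m|)$. As $|\mu_{N+1}|<e^{\gamma T}$, the function $e^{-\gamma t}w$ also decays exponentially for $t\to+\infty$. This contradicts Lemma~\ref{lem:gap}.

The operators $A(f^{-m}\xi^-,0)$ converge to the hyperbolic operator $M$. So the solutions bounded in the past form a space of dimension $\dim E^u$, and they are exactly those given by $v\in E^u$. If $\Pi^uS(g)v\neq0$, then (\ref{eq:future}) shows that the solution is unbounded in the future.
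\qed

\subsection{Joining two excursions}

A sequence $v_m$ in a complex Banach space \emph{has an expansion with moduli in $\mathcal M\subset(0,\infty)$} if for every $\varepsilon>0$
$$v_m=\sum_\rho\rho^mv_\rho(m)+O(\varepsilon^m),$$
where the sum is finite, $|\rho|\in\mathcal M$, and the $v_\rho$ are polynomials. The terms with $|\rho|>\varepsilon$ are uniquely determined. If the moduli are in $\mathcal M_0\cup\mathcal M_1$, we call the sum of the terms with $|\rho|\in\mathcal M_0$ the \emph{principal part}.

\begin{lemma}\label{lem:join}
Let $g_1,g_2\in\mathcal G$. For large $m$ the map $g_2f^mg_1$, with a suitable marked point, belongs to $\mathcal G$. The sequence $S(g_2f^mg_1)$ has an expansion with moduli in $\mathcal M_0\cup\mathcal M_1$, and its principal part is $S(g_2)M_E^mS(g_1)$.
\end{lemma}

\textbf{Proof:}
\emph{Step 1: a graph transform.} Write $f(\xi,\eta)=(\xi a(\xi,\eta),b(\xi,\eta))$ and extend $f$ and $A$ to a complex neighbourhood of $0$. The operators $A$ and $D_\eta b$ stay compact there, by the identity theorem applied modulo compact operators. Let $\lambda_1$ be the real $\ell$-th root of $\lambda=a(0)$.

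Let $y$ be a holomorphic map from the disc $|s|<\varepsilon$ to the complexification of $Y$, with supremum norm $\|y\|<\varepsilon$. It represents the curve $s\mapsto(s^\ell,y(s))$. For small $\varepsilon$, Rouch\'e's theorem shows that the equation
$$s\,a(s^\ell,y(s))^{1/\ell}=s',\qquad|s'|<\varepsilon,$$
with the root close to $\lambda_1$, has a unique solution $s=\chi_y(s')$. It satisfies $|\chi_y(s')|\leq\kappa_1|s'|$ with $\kappa_1<1$. For bounded holomorphic maps $\omega$ from the disc to $\Lin(E,X)$ put
$$\Gamma(y)=b(\chi_y^\ell,y\circ\chi_y),\qquad\mathcal L(y)\omega=A(\chi_y^\ell,y\circ\chi_y)\,(\omega\circ\chi_y).$$
Thus $\Gamma(y)$ represents the image of the curve under $f$, and $\mathcal L(y)$ transports solutions of (\ref{eq:bloch}) along with it. Both are holomorphic in $y$. Increasing $\kappa_1<1$ if necessary, we have $\|\Gamma(y)\|\leq\kappa_1\|y\|$.

The operators $D\Gamma(0)$ and $\mathcal L(0)$ have the form $v\mapsto K\cdot(v\circ\chi_0)$, where $K(s)$ is a holomorphic family of compact operators with $K(0)=\Sigma$ and $K(0)=M$, respectively. They are compact, being norm limits of the operators obtained by truncating the Taylor series of $v$. Suppose an eigenfunction vanishes at $0$ to order exactly $n\geq0$. Comparing the terms of degree $n$ shows that
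\begin{equation}\label{eq:eig}
\text{its eigenvalue is }\lambda_1^{-n}\text{ times an eigenvalue of }K(0).
\end{equation}
Note that $|\lambda_1|^{-1}\in\mathcal S$, because $\ell$ divides $L$.

\emph{Step 2: the incoming curve.} Since $\ell$ is odd, there is a real analytic parameter $s$ near $\xi_1^-$ such that $g_1(\xi,0)=(s^\ell,y_0(s))$. Put $\omega_0(s)=A_{g_1}(\xi,0)J^u(\xi)$ and define germs at $s=0$ by
$$y_{m+1}=\Gamma(y_m),\qquad\omega_{m+1}=\mathcal L(y_m)\omega_m.$$
As $y_m(0)\to0$, some $y_m$ is bounded by $\varepsilon$ on a small disc. From then on the radius of the disc grows by the factor $1/\kappa_1$ at each step, until it reaches $\varepsilon$. So for large $m$ we are in the setting of Step 1, and $\|y_m\|\to0$.

By (\ref{eq:eig}) and Lemma~\ref{lem:exp} in the appendix, $\omega_m$ has an expansion with moduli in $\mathcal M_0\cup\mathcal M_1$, and its principal part satisfies $\omega^0_{m+1}=\mathcal L(0)\omega^0_m$. We claim that
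\begin{equation}\label{eq:principal}
\omega^0_m(s)=J^u(s^\ell)M_E^mS(g_1).
\end{equation}
By (\ref{eq:jost}), $J^s(y_m(0))\omega_m(0)=M_E^mS(g_1)$. Taking principal parts gives $\Pi\omega_m^0(0)=M_E^mS(g_1)$. Since $\omega^0_{m+1}(0)=M\omega^0_m(0)$ and the moduli are in $\mathcal M_0$, the operator $\omega^0_m(0)$ takes values in $E$. So (\ref{eq:principal}) holds for $s=0$.

By (\ref{eq:jost}) again, both sides of (\ref{eq:principal}) satisfy the recurrence with $\mathcal L(0)$. If their difference were nonzero, the leading coefficient of one of its terms would be an eigenfunction of $\mathcal L(0)$ vanishing at $0$, with an eigenvalue of modulus in $\mathcal M_0$. By (\ref{eq:eig}) this modulus lies in $\mathcal M_1$, a contradiction.

\emph{Step 3: the exit.} Replacing $g_2$ by $g_2f^n$ only shifts $m$. So we may assume that the real $\ell$-th root $s_2\neq0$ of $\xi_2^-$ lies in our disc. The function
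$$F(y,s)=\pi_\xi g_2(s^\ell,y(s))$$
has, for $y=0$, a zero of order $\ell$ at $s_2$. Hence for small $y$ the equation $\partial_s^{\ell-1}F(y,s)=0$ has a unique solution $s(y)$ near $s_2$, and it is holomorphic in $y$.

For large $m$ the real function $F(y_m,\cdot)$ changes sign near $s_2$, so it has a zero of odd order at most $\ell$. This zero makes $g_2f^mg_1$ a crossing. By (\ref{eq:cross}), its trajectory approaches the union of the trajectories of $g_1$ and $g_2$ as $m\to\infty$, and so it satisfies $\sup|u|<B$. By the minimality of $\ell$ the order is exactly $\ell$. Thus $g_2f^mg_1\in\mathcal G$, and the zero is $s(y_m)$.

With $z(y)=(s(y)^\ell,y(s(y)))$ we obtain $S(g_2f^mg_1)=\mathcal V(y_m)\omega_m$, where
$$\mathcal V(y)\omega=J^s(\pi_\eta g_2(z(y)))\,A_{g_2}(z(y))\,\omega(s(y))$$
is a holomorphic family of bounded operators. By Lemma~\ref{lem:exp}, $\mathcal V(y_m)-\mathcal V(0)$ has an expansion with moduli in $\mathcal S$. Therefore the principal part is $\mathcal V(0)\omega^0_m$, which equals $S(g_2)M_E^mS(g_1)$ by (\ref{eq:principal}).
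\qed

\subsection{Proof of Theorem~\ref{thm:excursions}}

We now treat all $\theta\in\mathcal T$ at once and add the index $\theta$ to the notation. Put $n_\theta=\dim E^u_\theta$, and let
$$\mathbf S(g)=\left(\Lambda^{n_\theta}S_\theta(g)\right)_{\theta\in\mathcal T}$$
be the tuple of exterior powers. Tuples are multiplied componentwise. A \emph{test function} is a function of a tuple of the form $\Delta(\mathbf A)=\prod_\theta\psi_\theta(\mathbf A_\theta)$, where the $\psi_\theta$ are linear forms. Its composition with left or right multiplication by a fixed tuple is again a test function.

\emph{Claim 1. If $g_1,g_2\in\mathcal G$ and $\Delta(\mathbf S(g_2)\mathbf S(g_1))\neq0$, then $\Delta(\mathbf S(g_2f^mg_1))\neq0$ for infinitely many $m$.}

Fix $\theta$ and omit it. By Lemma~\ref{lem:join}, the sequence $\psi(\Lambda^nS(g_2f^mg_1))$ has an expansion. By \textbf{R2}, a product of $n$ moduli with a factor from $\mathcal M_1$ is not a product of $n$ elements of $\mathcal M_0$. So the terms whose moduli are products of $n$ elements of $\mathcal M_0$ add up to
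$$\psi\left(\Lambda^n(S(g_2)M_E^mS(g_1))\right).$$
This sum is nonzero for $m=0$, hence it does not vanish identically on any progression $q\Z$.

Truncate the expansions, for all $\theta$, below the moduli of these terms. Choose $q$ so that the $q$-th powers of the finitely many phases $\rho/|\rho|$ that occur generate a torsion-free group. For $m=qt$ the factor with index $\theta$ is then
$$t^{d_\theta}r_\theta^t\,(P_\theta(t)+o(1)),$$
where $r_\theta>0$ and $P_\theta$ is a nonzero linear combination of sequences $\zeta^t$ with $\zeta$ in this group. The group algebra is a ring of Laurent polynomials, so it has no zero divisors. Thus $\prod_\theta P_\theta$ is a nonzero trigonometric polynomial. Its mean square is positive, so it does not tend to $0$. This proves Claim~1.

\emph{Claim 2. A test function that vanishes on $\mathbf S(\mathcal G)$ vanishes at the identity.}

Fix $g\in\mathcal G$. We show by induction that all such functions vanish at $\mathbf S(g)^t$ for $t\geq1$. The case $t=1$ is clear. If $\Delta$ vanishes on $\mathbf S(\mathcal G)$, then by Claim~1 so does the test function $\mathbf A\mapsto\Delta(\mathbf S(g)\mathbf A)$. Evaluating it at $\mathbf S(g)^t$ gives the step from $t$ to $t+1$.

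Now $\Delta(\mathbf S(g)^t)$ is a linear function of the $t$-th power of $\bigotimes_\theta\Lambda^{n_\theta}S_\theta(g)$. This operator is invertible by Lemma~\ref{lem:S}. By the Cayley--Hamilton theorem, the identity is a linear combination of its positive powers. This proves Claim~2.

Finally, let $\Delta$ be the test function given by the minors in Lemma~\ref{lem:S}, so that
$$\Delta(\mathbf S(g))=\prod_{\theta\in\mathcal T}\det\left(\Pi^u_\theta S_\theta(g)|_{E^u_\theta}\right),\qquad\Delta(\Id)=1.$$
By Claim~2 there is $g_1\in\mathcal G$ with $\Delta(\mathbf S(g_1))\neq0$. Applying Claim~2 to $\mathbf A\mapsto\Delta(\mathbf A\mathbf S(g_1))$, we find $g_2\in\mathcal G$ with $\Delta(\mathbf S(g_2)\mathbf S(g_1))\neq0$. By Claim~1 and Lemma~\ref{lem:S}, the crossing $g_2f^mg_1$ has the required property for infinitely many $m$. The time between its two excursions grows with $m$, so infinitely many of these trajectories are different, as in the proof of Theorem~\ref{thm:chaos}.
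\qed

\begin{remark}
If $u^j$ has a homoclinic orbit at $\nu_0$ that is transverse in the usual sense, then we can take $\ell_0=1$ for this $j$. The homoclinic orbits of $u^j_\nu$ in Theorem~\ref{thm:robust} are then transverse in the usual sense as well. We have not used this assumption.
\end{remark}

\appendix

\section{Asymptotic expansions near an attracting fixed point}

Here $\mathcal S\subset(0,1)$ is a multiplicative semigroup that accumulates only at $0$, and all spaces are complex Banach spaces.

\begin{lemma}\label{lem:exp}
Let $\Gamma$ be holomorphic near $0$, with $\|\Gamma(y)\|\leq\kappa\|y\|$ for some $\kappa<1$. Assume that $D\Gamma(0)$ is compact and that the moduli of its nonzero eigenvalues lie in $\mathcal S$. Let $\mathcal L(y)$ be a holomorphic family of bounded operators with $\mathcal L(0)$ compact, and let $\mathcal M$ be the set of moduli of the nonzero eigenvalues of $\mathcal L(0)$. Suppose that $y_{m+1}=\Gamma(y_m)$ and $\omega_{m+1}=\mathcal L(y_m)\omega_m$ for large $m$. Then
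\begin{enumerate}
\item for every map $\Psi$ holomorphic near $0$, the sequence $\Psi(y_m)-\Psi(0)$ has an expansion with moduli in $\mathcal S$;
\item the sequence $\omega_m$ has an expansion with moduli in $\mathcal M\cup\mathcal{SM}$, and each of its terms with modulus outside $\mathcal{SM}$ satisfies the recurrence with $\mathcal L(0)$.
\end{enumerate}
\end{lemma}

\textbf{Proof:}
Call a finite sum $\sum\rho^mv_\rho(m)$ an exponential polynomial with bases $\rho$. We begin with a linear statement. Let $K$ be compact and $v_{m+1}=Kv_m+h_m$, where $h_m$ is an exponential polynomial up to $O(\varepsilon^m)$. Then for every $\varepsilon'>\varepsilon$ the sequence $v_m$ is an exponential polynomial up to $O(\varepsilon'^m)$, and its bases are bases of $h_m$ or eigenvalues of $K$.

Indeed, each term $\rho^mh_\rho(m)$ has a particular solution of the same form. It is found separately on the finite-dimensional generalized eigenspace of $\rho$ and on the complement, where $K-\rho$ is invertible. For the remainder, split the spectrum by a circle with radius in $(\varepsilon,\varepsilon')$. On the inner part the solution is $O(\varepsilon'^m)$. On the finite-dimensional outer part, variation of constants summed from $+\infty$ gives a homogeneous solution plus $O(\varepsilon'^m)$.

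Increase $\kappa$ so that $\max\mathcal S<\kappa<1$. We have $y_m=O(\kappa^m)$. Suppose that $y_m=e_m+O(\varepsilon^m)$ with $\varepsilon\leq\kappa$, where $e_m$ is an exponential polynomial with moduli in $\mathcal S$. The nonlinear part $\Gamma_2=\Gamma-D\Gamma(0)$ satisfies
$$\Gamma_2(y_m)=\Gamma_2(e_m)+O((\kappa\varepsilon)^m),$$
and $\Gamma_2(e_m)$ has an expansion with moduli in $\mathcal S$ by Taylor's formula. The linear statement improves $\varepsilon$ to $\sqrt\kappa\,\varepsilon$. By induction $y_m$ has an expansion, and Taylor's formula for $\Psi$ gives the first assertion.

For the second, start from $\omega_m=O(C^m)$ and write
$$\omega_{m+1}=\mathcal L(0)\omega_m+h_m,\qquad h_m=(\mathcal L(y_m)-\mathcal L(0))\omega_m.$$
If $\omega_m$ is known up to $O(\varepsilon^m)$ with moduli in $\mathcal M\cup\mathcal{SM}$, then $h_m$ is known up to $O((\kappa\varepsilon)^m)$ with moduli in $\mathcal{SM}$. Again $\varepsilon$ improves to $\sqrt\kappa\,\varepsilon$, and the expansion follows. The last statement is obtained by comparing the terms with moduli outside $\mathcal{SM}$ on both sides of the recurrence.
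\qed

\begin{thebibliography}{FNST}

\bibitem[AK]{AK} G. Arioli, H. Koch, \emph{Integration of dissipative partial differential equations: a case study}, SIAM J. Appl. Dyn. Syst. 9 (2010), 1119--1133.

\bibitem[BW]{BW} K. Burns, H. Weiss, \emph{A geometric criterion for positive topological entropy}, Comm. Math. Phys. 172 (1995), 95--118.

\bibitem[Ca]{Ca} M. Cadiot, \emph{The Navier--Stokes equations are chaotic}, arXiv:2612.09214.

\bibitem[CR]{CR} R. Churchill, D. Rod, \emph{Pathology in dynamical systems III: analytic Hamiltonians}, J. Differential Equations 37 (1980), 23--38.

\bibitem[EBMR]{EBMR} R. Edson, J. Bunder, T. Mattner, A. Roberts, \emph{Lyapunov exponents of the Kuramoto-Sivashinsky PDE}, arXiv:1902.09651.

\bibitem[FNST]{FNST} C. Foias, B. Nicolaenko, G. Sell, R. Temam, \emph{Inertial manifolds for the Kuramoto-Sivashinsky equation and an estimate of their lowest dimension}, J. Math. Pures Appl. 67 (1988), 197--226.

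\bibitem[He]{He} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem[KNS]{KNS} I. Kevrekidis, B. Nicolaenko, J. Scovel, \emph{Back in the saddle again: a computer assisted study of the Kuramoto-Sivashinsky equation}, SIAM J. Appl. Math. 50 (1990), 760--790.

\bibitem[Ku]{Ku} P. Kuchment, \emph{Floquet Theory for Partial Differential Equations}, Birkh\"auser, 1993.

\bibitem[LM]{LM} A. Loh, J.D. Mireles James, \emph{Data-driven discovery and rigorous certification of periodic solutions in infinite-dimensional dynamical systems}, arXiv:2611.16706.

\bibitem[R]{R} V. Rayskin, \emph{Homoclinic tangencies in $\R^n$}, Discrete Contin. Dyn. Syst. 12 (2005), 465--480.

\bibitem[Sh]{Sh} L.P. Shilnikov, \emph{On a Poincar\'e--Birkhoff problem}, Math. USSR-Sb. 3 (1967), 353--371.

\bibitem[T]{T} L.E. Thomas, \emph{Time dependent approach to scattering from impurities in a crystal}, Comm. Math. Phys. 33 (1973), 335--343.

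\bibitem[WZ1]{WZ1} D. Wilczak, P. Zgliczy\'nski, \emph{A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto-Sivashinsky PDE on the line}, J. Differential Equations 269 (2020), 8509--8548.

\bibitem[WZ2]{WZ2} D. Wilczak, P. Zgliczy\'nski, \emph{Symbolic dynamics for the Kuramoto-Sivashinsky PDE on the line: connecting orbits between periodic orbits}, arXiv:2405.17087.

\bibitem[Z]{Z} P. Zgliczy\'nski, \emph{Rigorous numerics for dissipative partial differential equations II. Periodic orbit for the Kuramoto-Sivashinsky PDE --- a computer-assisted proof}, Found. Comput. Math. 4 (2004), 157--185.

\end{thebibliography}
\end{document}
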